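\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corE}{Corollary E}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Maps between automorphism groups of free groups]{Maps between automorphism groups of free groups in an exponential range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 20F65, 20F28}


\keywords{automorphism groups of free groups, super-rigidity}

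\begin{abstract}
For $n\ge 18$ we classify the homomorphisms from $\Aut(F_n)$ to $\Aut(F_m)$ and $\Out(F_m)$ whenever $m<(2^{\lfloor n/2\rfloor}-1)(2^{\lceil n/2\rceil}-1)$. Up to conjugation and a twist by the determinant, each is a diagonal action on a free product $F_n*\dots*F_n*F_k$. The range is asymptotically optimal, since the statement fails for $m=2^n-2$.

It follows that for $m\neq n$ in this range, every homomorphism $\Out(F_n)\to\Out(F_m)$ has image of order at most $2$.
\end{abstract}

\maketitle

\section{Introduction}

Super-rigidity tells one both when a higher-rank lattice has no interesting maps to a given linear group, and where such maps come from when they exist. Bridson and Vogtmann \cite{BV1} proved a statement of the first kind for automorphism groups of free groups: for $n\ge3$ and $m<n$, a homomorphism from $\Aut(F_n)$ to $\Aut(F_m)$ or $\Out(F_m)$ has image of order at most $2$. This article proves a statement of the second kind, in which $m$ is allowed to be almost as large as $2^n$.

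If $0\le rn\le m$, write $F_m=F_n*\dots*F_n*F_{m-rn}$ with $r$ copies of $F_n$. Letting $\Aut(F_n)$ act on all of these copies at once, and trivially on the last factor, gives the \emph{diagonal} homomorphism
$$\delta_r\colon\Aut(F_n)\to\Aut(F_m).$$
We use the same name for the induced map to $\Out(F_m)$. A homomorphism from $\Aut(F_n)$ to either group is called \emph{standard} if it is conjugate to one of the form $g\mapsto\delta_r(g)\,\theta(\det g)$, where $\theta$ is a homomorphism from $\{\pm1\}$ to the centralizer of the image of $\delta_r$. Put
$$b(n)=(2^{\lfloor n/2\rfloor}-1)(2^{\lceil n/2\rceil}-1)=2^n-O(2^{n/2}).$$

\begin{thmA}
If $n\ge18$ and $m<b(n)$, then every homomorphism from $\Aut(F_n)$ to $\Aut(F_m)$ or $\Out(F_m)$ is standard.
\end{thmA}

When $m<n$ one must have $r=0$, which is the conclusion of \cite{BV1}. The bound $b(n)$ is asymptotically optimal. Indeed $\GL(n,\Z/2)$ permutes the edges of the graph that has two vertices joined by $2^n-1$ edges, and this gives a non-standard homomorphism with $m=2^n-2$. For $n=18$, for example, Theorem A holds for $m<261121$ and fails for $m=262142$.

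Earlier work on the case $m>n$ has concentrated on maps $\Out(F_n)\to\Out(F_m)$, motivated by the question of when there is an embedding \cite[Question 20]{BV2}. Extending a construction of Bogopolski and Puga \cite{BP}, Bridson and Vogtmann \cite{BV3} found embeddings for $m=p^n(n-1)+1$, where $p>1$ is coprime to $n-1$. They also showed that the image has order at most $2$ if $8<n<m\le 2n-2$. Kielak \cite{Ki} proved the same for $n\ge6$ and $n<m<\binom n2$, and showed that for even $n\ge6$ the image is finite when $n<m<\binom{n+1}2$; see also \cite{BKP}. We know of no earlier result beyond this quadratic range. Theorem A shows that exponential growth is necessary.

\begin{corB}
If $n\ge18$, $m<b(n)$ and $m\ne n$, then every homomorphism $\Out(F_n)\to\Out(F_m)$ has image of order at most $2$.
\end{corB}

Thus for even $n\ge 18$, the least $m>n$ for which $\Out(F_n)$ embeds in $\Out(F_m)$ lies between $b(n)$ and $2^n(n-1)+1$.

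Let $\SAut(F_n)$ be the kernel of $\det$. In section 7 we deduce Theorem A from the following two results, the first of which places no restriction on $m$.

\begin{thmC}
Let $n\ge18$. A homomorphism from $\SAut(F_n)$ to $\Aut(F_m)$ or $\Out(F_m)$ is conjugate to the restriction of some $\delta_r$ if and only if the image of a Nielsen move acts unipotently on $H_1(F_m)$.
\end{thmC}

\begin{thmD}
If $n\ge12$ and $d<b(n)$, then every homomorphism $\SAut(F_n)\to\GL(d,\C)$ sends Nielsen moves to unipotent matrices.
\end{thmD}

Theorem D also constrains other kinds of action.

\begin{corE}
If $n\ge12$, then $\SAut(F_n)$ has no non-trivial unitary representation of dimension less than $b(n)$, and no non-trivial action on a set with at most $b(n)$ elements.
\end{corE}

This too is asymptotically optimal. For actions on sets, Baumeister, Kielak and Pierro \cite{BKP} had obtained an exponential lower bound, whose size is $O(1.71^n)$.

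The proof of Theorem C has three steps. First, the description of the abelian subgroups of $\Out(F_m)$ by Feighn and Handel \cite{FH} is used to show that automorphisms with disjoint supports act on different parts of $H_1(F_m)$. Next we realize finite subgroups on graphs, a strategy taken from \cite{BV3} and \cite{Ki}, and so express $F_m$ as an amalgam of $n$ copies of a group $Q$. Finally, a Nielsen move defines an associative comultiplication on $Q$, and a relative form of a theorem of Kan \cite{Kan} provides a basis in which the action is diagonal.

We do not determine what happens for $b(n)\le m<2^n-2$, or for $n<18$. As in \cite{BV1}, torsion is essential, and the results do not pass to subgroups of finite index: one such subgroup of $\Out(F_n)$ embeds in $\Out(F_{2n-1})$ \cite{BV3}.

\section{Some subgroups and relations in $\SAut(F_n)$}

Throughout, $n\ge12$, $N=\{1,\dots,n\}$ and $G=\SAut(F_n)$. Automorphisms act on the left. Fix a basis $a_1,\dots,a_n$ of $F_n$; basis elements not mentioned in the definition of an automorphism are understood to be fixed. We have the inversions $\e_i\colon a_i\mapsto a_i^{-1}$, the group $A_n=\Alt(N)$ of even permutations of the basis, and the Nielsen moves
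$$\lambda_{ij}\colon a_i\mapsto a_ja_i,\qquad \rho_{ij}\colon a_i\mapsto a_ia_j .$$
Gersten \cite{Ge1} gave a presentation of $G$ whose generators are the Nielsen moves and in which each relator involves at most four indices. Evaluating on the basis, one checks that for distinct $i,j,k$
\begin{equation}\label{st}
\lambda_{jk}\lambda_{ij}=\lambda_{ij}\lambda_{ik}\lambda_{jk},
\end{equation}
and that
\begin{equation}\label{om}
\rho_{21}=\lambda_{12}\lambda_{21}^{-1}\omega_{12},\quad\text{where }\ \omega_{ij}\colon a_i\mapsto a_j^{-1},\ a_j\mapsto a_i .
\end{equation}

Let $E$ be the group generated by the products $\e_i\e_j$, and let $D=E\rtimes A_n$. Since $\e_i\e_j$ conjugates $\lambda_{ij}$ to $\rho_{ij}$, the Nielsen moves are all conjugate under $D$. By \eqref{st}, $G$ is perfect. Moreover, as observed in \cite{BV1}, a homomorphism from $G$ that kills $A_n$ is trivial: the $\lambda_{ij}$ then have a common image $x$, and \eqref{st} reads $x^2=x^3$.

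For $S\subset N$, let $F(S)=\langle a_i\mid i\in S\rangle$. Let $G_S=\SAut(F(S))$, the subgroup of $G$ generated by the Nielsen moves with indices in $S$, and let $D_S=D\cap G_S$. If $S$ and $T$ are disjoint then $G_S$ and $G_T$ commute. If they intersect and each has at least three elements, then $D_S$ and $D_T$ generate $D_{S\cup T}$. The stabilizer of $a_i$ in $D$ is $D_{N-i}$.

Let $|T|\ge4$ and put $a_0=1$. For $\pi\in\Alt(T\cup\{0\})$ define
$$\gamma^T_\pi\colon a_i\mapsto a_{\pi(0)}^{-1}a_{\pi(i)}\qquad(i\in T).$$
These automorphisms form a subgroup $C_T\cong A_{|T|+1}$ of $G_T$. If $i\notin T$ and $\pi(0)=j\in T$, then
\begin{equation}\label{cage}
\gamma_\pi^{T\cup\{i\}}(\gamma^T_\pi)^{-1}=\lambda_{ij}^{-1}.
\end{equation}

Finally, for $w\in F(T)$ and $I\subset N-T$, let $\rho_{I,w}$ send $a_i$ to $a_iw$ for all $i\in I$. We write $\rho_{i,w}$ when $I=\{i\}$. For each $i\notin T$ the map $w\mapsto\rho_{i,w}$ embeds $F(T)$ in $G$. These copies of $F(T)$ commute with one another, and $g\rho_{i,w}g^{-1}=\rho_{i,g(w)}$ for $g\in G_T$.

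\begin{lemma}\label{conj}
The following conjugacies hold in $G$.
\begin{enumerate}
\item[(i)] For fixed $w\in F(T)$, the elements $\rho_{I,w}$ with $\emptyset\ne I\subset N-T$ are all conjugate.
\item[(ii)] $\rho_{21}\rho_{43}\e_1\e_3$ is conjugate to $(1\,2)(3\,4)$.
\item[(iii)] If $|T|\ge4$ and $j\in N-T$, the elements $\rho_{j,a_{\pi(0)}}\gamma^T_\pi$ form a subgroup conjugate to $\Alt(T\cup\{j\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we change basis by a product of Nielsen moves and their inverses. For (i), choose $i\in I$. Then $\rho_{I,w}$ fixes $a_ja_i^{-1}$ for $j\in I-i$, so it is conjugate to $\rho_{i,w}$; the case $I=N-T$ shows that the various $\rho_{i,w}$ are conjugate. The element in (ii) interchanges $a_2$ with $a_2a_1$ and $a_4$ with $a_4a_3$. The element in (iii) sends $a_ja_i$ to $a_ja_{\pi(i)}$ for each $i\in T\cup\{0\}$.
\end{proof}

\section{Maps to linear groups of small dimension}

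In this section $\psi\colon G\to\GL(d,\C)$ is a homomorphism, and $\tr g$ means the trace of $\psi(g)$. Conjugacies like those in Lemma \ref{conj}(i) lie behind the theorems of Formanek and Procesi \cite{FP} and Gersten \cite{Ge2}, and the next lemma is a variation on their ideas. For related constraints on eigenvalues and translation lengths, see \cite{PP}, \cite{Br} and \cite{RW}.

\begin{lemma}\label{finite}
Let $|T|\le n-3$ and $i\notin T$. Every composition factor of the representation $w\mapsto\psi(\rho_{i,w})$ of $F(T)$ has finite image.
\end{lemma}

\begin{proof}
We may assume that $i=1$ and that $1,2,3\notin T$. Fix $w\in F(T)$ and a homomorphism of abstract groups $h\colon\C^*\to\R$. Put the commuting matrices $\psi(\rho_{j,w})$, $j=1,2,3$, simultaneously in triangular form, and apply $h$ to their diagonal entries to obtain $v_1,v_2,v_3\in\R^d$. By Lemma \ref{conj}(i), the seven non-empty sums of these vectors have the same Euclidean length. The identity
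$$|v_1+v_2+v_3|^2-\sum_{j<k}|v_j+v_k|^2+\sum_j|v_j|^2=0$$
shows that this length is zero. As $h$ was arbitrary, the eigenvalues of $\psi(\rho_{1,w})$ are roots of unity.

These eigenvalues have degree at most $d$ over the finitely generated field generated by the entries of $\psi(G)$, so only finitely many occur as $w$ varies. An irreducible linear group with finitely many traces is finite, by Burnside's theorem.
\end{proof}

The count of characters in the following proof is in the spirit of Landazuri and Seitz \cite{LS}.

\begin{thmD}
If $n\ge12$ and $d<b(n)$, then $\psi$ sends Nielsen moves to unipotent matrices.
\end{thmD}

\begin{proof}
Let $k=\lceil n/2\rceil$, $\ell=\lfloor n/2\rfloor$ and $T=\{k+1,\dots,n\}$. The elements $\rho_{i,w}$ with $i\le k$ and $w\in F(T)$ generate a subgroup $M\cong F(T)^k$. Each composition factor of $\psi|_M$ has the form $\sigma_1\otimes\dots\otimes\sigma_k$, where the $\sigma_i$ are irreducible representations of $F(T)$, with finite image by Lemma \ref{finite}. Since $G_T$ normalizes $M$, precomposing all of the $\sigma_i$ with an element of $G_T$ gives another composition factor.

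\smallskip
\noindent{\bf Step 1.} \emph{If $c=[a_{n-1},a_n]$, then $\psi(\rho_{1,c})$ is unipotent.}

Suppose not. Its eigenvalues are roots of unity, so its trace is not $d$. By Lemma \ref{conj}(i),
$$\tr\prod_{i=1}^k\bigl(1-\psi(\rho_{i,c})\bigr)=\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}\tr\rho_{I,c}=d-\tr\rho_{1,c}\ne0 .$$
Hence there is a composition factor with $\sigma_i(c)\ne1$ for all $i$. Each $\sigma_i$ then has dimension at least $2$, and since $4^k>d$, one of them, say $\sigma$, has dimension $2$ or $3$.

The group $\langle\sigma(a_{n-1}),\sigma(a_n)\rangle$ is finite and non-abelian, so its order is at least $6$. Either it is irreducible, or its only proper non-zero invariant subspaces are a line and a complementary plane. In the latter case some basis element of $F(T)$ does not preserve the line. By complete reducibility, in both cases there are three basis elements, including $a_{n-1}$ and $a_n$, whose images generate an irreducible group.

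Using $G_T$, we can multiply the other $\ell-3$ basis elements by arbitrary words in $a_{n-1}$ and $a_n$. This turns $\sigma$ into at least $6^{\ell-3}\ge2^\ell$ different representations. They agree on our three basis elements, so by Schur's lemma no two are isomorphic. Thus $\psi|_M$ has at least $2^\ell$ composition factors of dimension at least $2^k$, contradicting $d<2^n$.

\smallskip
\noindent{\bf Step 2.} \emph{In every composition factor, each $\sigma_i$ is a homomorphism to $\{\pm1\}$.}

Choose $T'\supset T$ with $|T'|=n-3$ and $i\notin T'$. It is enough to prove the claim for a composition factor $\sigma$ of the representation $w\mapsto\psi(\rho_{i,w})$ of $F(T')$. The image of $\sigma$ is finite. By Step 1 and conjugation by $A_n$, the commutator of any two basis elements has unipotent, hence trivial, image. So $\sigma$ is one-dimensional. If some $\sigma(a_j)$ had order at least $3$, then multiplying the other basis elements of $F(T')$ by powers of $a_j$ would produce at least $3^{n-4}>2^n$ different composition factors, which is impossible.

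\smallskip
\noindent{\bf Step 3.} \emph{Counting the composition factors.}

We may now regard each composition factor of $\psi|_M$ as a homomorphism $\chi=(\sigma_1,\dots,\sigma_k)\colon F(T)\to\{\pm1\}^k$. Suppose that the Nielsen moves are not unipotent, so that their common trace $t$ is not $d$. For $y\ne1$ in $\{\pm1\}^k$, the number of composition factors with $\chi(a_n)=y$ is
$$2^{-k}\sum_{I\subset\{1,\dots,k\}}\Bigl(\prod_{i\in I}y_i\Bigr)\tr\rho_{I,a_n}=2^{-k}(d-t)\ne0 .$$
So the non-trivial subgroups $U$ that occur as images of the $\chi$ cover $\{\pm1\}^k$. Since $G_T$ maps onto $\GL(\ell,\Z/2)$, every epimorphism from $F(T)$ to such a $U$ is a composition factor. If $|U|=2^s$, then $1\le s\le\ell$ and the number of these epimorphisms is $\prod_{j=0}^{s-1}(2^\ell-2^j)\ge(2^\ell-1)(|U|-1)$. Summing over $U$ gives $d\ge(2^\ell-1)(2^k-1)=b(n)$, a contradiction.
\end{proof}

Corollary E follows, because a unipotent unitary matrix is trivial, and an action on $d+1$ points gives a unitary representation of dimension $d$ with the same kernel. We record one more consequence of Lemma \ref{finite}, valid for all $d$.

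\begin{lemma}\label{trace}
Suppose that $\psi$ sends Nielsen moves to unipotent matrices. Then $\tr\,(1\,2)(3\,4)=\tr\e_1\e_3$. If $4\le|T|\le n-3$ and $j\in N-T$, then the fixed subspaces of $C_T$ and $\Alt(T\cup\{j\})$ have the same dimension.
\end{lemma}

\begin{proof}
Let $|T|\le n-3$ and $R=\{\rho_{j,w}\mid w\in F(T)\}$. The composition factors of $\psi|_R$ have finite images generated by unipotents, so they are trivial. Hence $R$ acts trivially on the composition factors of the restriction of $\psi$ to $R\rtimes G_T$, and
$$\tr\rho_{j,w}g=\tr g\qquad(w\in F(T),\ g\in G_T).$$
Applying this twice gives $\tr\rho_{21}\rho_{43}\e_1\e_3=\tr\e_1\e_3$, so the first assertion follows from Lemma \ref{conj}(ii). The second follows from Lemma \ref{conj}(iii) by averaging traces.
\end{proof}

\section{Maps that are unipotent on homology}

In this section and the next, $n\ge18$, $m\ge2$, and $\phi\colon G\to\Out(F_m)$ is a homomorphism under which the Nielsen moves act unipotently on $V=H_1(F_m;\C)$.

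We need the following part of the disintegration theorem of Feighn and Handel \cite[Section 6 and Theorem 7.2]{FH}. Let $A\subset\Out(F_m)$ be abelian. Then there is a cellular homotopy equivalence $f$ of a marked graph, preserving a filtration by subgraphs, whose non-fixed strata are partitioned into families $\mathcal X_1,\dots,\mathcal X_p$ with the following property. For certain ``admissible'' tuples $\mathbf t=(t_1,\dots,t_p)$ of non-negative integers there is a homotopy equivalence $f_{\mathbf t}$ that sends each edge $e$ of $\mathcal X_i$ to the tightened path $f^{t_i}(e)$ and fixes the remaining edges. The subgroup $\mathcal D\subset\Out(F_m)$ generated by the classes of the $f_{\mathbf t}$ meets $A$ in a subgroup of finite index in $A$.

\begin{lemma}\label{rankone}
If $A\subset\Out(F_m)$ is abelian and $\chi\colon A\to\C^*$ is a composition factor of $V$, then $\chi(A)$ is virtually cyclic.
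\end{lemma}

\begin{proof}
The action of $f$ on cellular $1$-chains is block triangular, with one diagonal block for each stratum. The same is true of $f_{\mathbf t}$, whose block for a stratum in $\mathcal X_i$ is the $t_i$-th power of the block of $f$. Put each block of $f$ in triangular form. Then all the $f_{\mathbf t}$ become triangular, and each diagonal entry, as a function of $\mathbf t$, is either $1$ or $\mu^{t_i}$ for a fixed $\mu$ and $i$. As $V$ is an invariant subspace of the $1$-chains, its composition factors under $\mathcal D$ are characters with cyclic image. One of them agrees with $\chi$ on $A\cap\mathcal D$.
\end{proof}

\begin{proposition}\label{disjoint}
If $S,T\subset N$ are disjoint and $A\subset G_S$, $B\subset G_T$ are finite subgroups, then $V=V^A+V^B$.
\end{proposition}

\begin{proof}
It suffices to show that in each composition factor $\sigma\otimes\tau$ of $V$ under $G_S\times G_T$, one of $\sigma$ and $\tau$ is trivial. Suppose that neither is. Choose a Nielsen move $\nu\in G_S$ with $\sigma(\nu)\ne1$. Since $\sigma(G_S)$ spans the full matrix algebra, there is $g\in G_S$ with $\tr\sigma(g\nu)\ne\tr\sigma(g)$. As $\nu$ acts unipotently,
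$$P(j)=\tr\sigma(g\nu^j)$$
is a non-constant polynomial in $j$. In the same way $\tau$ has unbounded traces, so some $\tau(h)$ has an eigenvalue $\beta$ with $|\beta|>1$.

Let $\Lambda_J$ be the set of all eigenvalues of the matrices $\sigma(g\nu^j)$ with $1\le j\le J$. They are eigenvalues of elements of $\GL(m,\Z)$, hence algebraic units of degree at most $m$. By Lemma \ref{rankone}, applied to $\langle\phi(g\nu^j),\phi(h)\rangle$, each $\alpha\in\Lambda_J$ satisfies a relation $\alpha^p=\beta^q$ with integers $p,q$ not both zero, and $p\ne0$ because $|\beta|>1$. Put
$$e(\alpha)=q/p=\log|\alpha|/\log|\beta|.$$
The entries of $\sigma(g\nu^j)^{\pm1}$ are polynomials in $j$, so $|e(\alpha)|=O(\log J)$.

If $|e(\alpha)-e(\alpha')|\le1$, then $\alpha/\alpha'$ is an algebraic integer of degree at most $m^2$. Each of its Galois conjugates has modulus $|\beta'|^{e(\alpha)-e(\alpha')}$ for some conjugate $\beta'$ of $\beta$, and so is bounded independently of $J$. There are only finitely many such algebraic integers. It follows that $|\Lambda_J|=O(\log J)$. Each of $P(1),\dots,P(J)$ is a sum of at most $m$ elements of $\Lambda_J$, so these numbers take $O((\log J)^m)$ values. But they take at least $J/\deg P$ values, a contradiction for large $J$.
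\end{proof}

\section{Maps from finite subgroups}

The realization theorem of Culler \cite{Cu}, Khramtsov \cite{Kh} and Zimmermann \cite{Zi} says that any homomorphism from a finite group to $\Out(F_m)$ is induced by an action on a finite connected graph with fundamental group $F_m$. After collapsing separating edges and subdividing, we may assume that no edge separates and that no edge is inverted. We call such a graph a \emph{realization}.

\begin{lemma}\label{edges}
Let $A$ and $B$ be finite groups, each generated by subgroups isomorphic to $A_6$. Suppose that $A\times B$ acts on a finite connected graph $X$ without separating edges, and that $H_1(X;\C)$ is the sum of the fixed subspaces of $A$ and $B$. Then each edge of $X$ is fixed pointwise by $A$ or by $B$.
\end{lemma}

\begin{proof}
Note that $A$ and $B$ can act only trivially on an arc, on a circle, or on a set with fewer than $6$ elements. Suppose that the edge $e$ is fixed by neither group. Collapse all edges outside its orbit to obtain a graph $Z$. Then $Z$ has no separating edges and is not a circle. Its homology $H=H_1(Z;\C)$ is a quotient of $H_1(X;\C)$, so $H=H^A+H^B$.

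Give $Z$ the cell structure in which every vertex has valence at least $3$, and let $p$ be the number of edges. There are at most $2p/3$ vertices, so $\dim H>p/3$. On the other hand $A\times B$ is transitive on edges, so the $A$-orbits of edges all have the same size. This size is at least $6$, since otherwise $A$ would act trivially on $Z$. Hence $\dim H^A\le p/6$, and likewise $\dim H^B\le p/6$, a contradiction.
\end{proof}

The groups $D_S$ with $|S|=6$ and $C_T$ with $|T|\in\{5,6\}$ are generated by copies of $A_6$. By Proposition \ref{disjoint}, the lemma applies to any two of them with disjoint index sets.

Let $X$ be a realization of $\phi|_D$. Let $X_0$ be the subgraph fixed by $D$, and $X_i$ the subgraph fixed by $D_{N-i}$. Then $X_i\cap X_j=X_0$ for $i\ne j$, the group $E$ preserves each $X_i$, and $A_n$ permutes $X_1,\dots,X_n$ according to its action on $N$.

\begin{lemma}\label{union}
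$X=X_1\cup\dots\cup X_n$, and the graphs $X_0,X_1,\dots,X_n$ are non-empty and connected.
\end{lemma}

\begin{proof}
Given an edge $e$, choose $U\subset N$ as large as possible such that $D_U$ fixes $e$. If $U\ne N$ then some $D_S$ with $|S|=6$ moves $e$. By Lemma \ref{edges}, every $D_T$ with $|T|=6$ and $T\subset N-S$ then fixes $e$, so $|U|\ge n-6\ge12$. If there were two indices $i,j\notin U$, we could choose disjoint $5$-element sets $S',T'\subset U$. One of $D_{S'\cup\{i\}}$ and $D_{T'\cup\{j\}}$ would fix $e$, contradicting the choice of $U$. Thus the $X_i$ cover $X$. Since $X$ is connected, $X_0$ is non-empty. Note also that a connected subset of $X-X_0$ lies in a single $X_i$.

Each oriented edge is fixed by the stabilizer of some $a_i$. So every irreducible $D$-submodule of $V$ occurs in the permutation module on $\{a_1^{\pm1},\dots,a_n^{\pm1}\}$. This module is the sum of three irreducibles: the trivial module, $H_1(F_n;\C)$, and the $(n-1)$-dimensional standard module of $D/E=A_n$. The elements $(1\,2)(3\,4)$ and $\e_1\e_3$ have equal traces on the first two, and traces $n-5$ and $n-1$ on the third. By Lemma \ref{trace} the third does not occur in $V$. Therefore $V^E=V^D$.

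Suppose that $X_0$ is disconnected, and take a shortest edge path $p$ between different components. Its interior misses $X_0$, so we may assume that it lies in $X_1$. The chain $c=\sum_{g\in E}gp$ is supported on edges of $X_1$ not in $X_0$, and $\partial c=|E|\,\partial p$ is non-zero and $D$-invariant. Then $c-(1\,2\,3)c$ is a cycle fixed by $E$. It involves edges of $X_1-X_0$ but none of $X_3-X_0$, so it is not fixed by $A_n$. This contradicts $V^E=V^D$, so $X_0$ is connected. Finally, a shortest path from a point of $X_i$ to $X_0$ stays in $X_i$, so $X_i$ is connected.
\end{proof}

Choose a base vertex in $X_0$. This lifts $\phi|_D$ to an action of $D$ on $F_m=\pi_1X$. For $S\subset N$ put $X_S=X_0\cup\bigcup_{i\in S}X_i$, and let
$$K=\pi_1X_0,\qquad Q_i=\pi_1X_i,\qquad Q_S=\pi_1X_S,\qquad r=\rk Q_i-\rk K .$$
Lemma \ref{union} has the following consequences.
\begin{enumerate}
\item[(a)] $F_m$ is the free product of the $Q_i$ amalgamated along their common free factor $K$. Each $Q_S$ is a free factor of rank $m-r|N-S|$, and $Q_S\cap Q_T=Q_{S\cap T}$.
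\item[(b)] If $S$ is the set of indices fixed by $\pi\in A_n$, then the fixed set of $\pi$ in $X$ is $X_S$. Hence the subgroup of $F_m$ fixed by $\pi$ is $Q_S$.
\item[(c)] As an $A_n$-module, $V$ is the sum of a trivial module and $r$ copies of the permutation module $\C^n$.
\end{enumerate}
If $r=0$ then $\phi$ kills $A_n$ and is trivial. For the rest of this section we assume that $r\ge1$.

Say that $g\in G$ \emph{fixes $B\subset F_m$ outerly} if some representative of $\phi(g)$ is the identity on the subgroup $B$. The elements with this property form a group, which depends only on the conjugacy class of $B$. If $B$ is non-abelian then the representative is unique.

\begin{lemma}\label{cages}
If $S,T\subset N$ are disjoint, $|S|=3$ and $|T|\in\{5,6\}$, then $C_T$ fixes $Q_S$ outerly.
\end{lemma}

\begin{proof}
Let $t=|T|$. Put $s=3$ if $t=5$ and $s=2$ if $t=6$. Since $st\le15\le n-3$, there are disjoint $t$-element sets $T=T_1,\dots,T_s$ in $N-S$. Let $S'\supset S$ be the complement of their union. Choose a product $\zeta$ of $t$ disjoint $s$-cycles that permutes the $T_i$ cyclically, and note that $\zeta$ is even. Write $C_i=C_{T_i}$ and $C=C_1\times\dots\times C_s$.

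By Proposition \ref{disjoint}, $V=V^C\oplus U_1\oplus\dots\oplus U_s$, where $U_i$ is the sum of the non-trivial irreducible $C_i$-submodules. By Lemma \ref{trace} and (c), $\dim U_i=tr$, so $\dim V^C=m-str$. By (c) this is also the trace of $\zeta$ on $V$. As $\zeta$ permutes the $U_i$ cyclically, it is the trace of $\zeta$ on $V^C$. Hence $\zeta$ acts trivially on $V^C$.

Let $X'$ be a realization of the restriction of $\phi$ to $C\rtimes\langle\zeta\rangle$. Let $Y$ be the core of $X'/C$, obtained by repeatedly deleting vertices of valence one. Then $H_1(Y;\C)\cong V^C$, so $Y$ has rank $\rk Q_{S'}\ge3$ and $\zeta$ acts trivially on its homology. A homologically trivial outer automorphism of finite order is trivial \cite{BT}, and an automorphism of a core graph of rank at least $2$ that is homotopic to the identity is the identity. So $\zeta$ acts trivially on $Y$.

Let $e$ be an edge of $X'$ lying over $Y$. Then $\zeta e\in Ce$. If $e$ were moved by $C_i$, then $\zeta e$ would be moved both by $C_i$ and by $\zeta C_i\zeta^{-1}$, contrary to Lemma \ref{edges}. So $C$ fixes $e$. Thus the preimage of $Y$ in $X'$ is a copy of $Y$, fixed pointwise by $C$ and $\zeta$. Its fundamental group is a free factor $B\subset F_m$, of the same rank as $Q_{S'}$, which $C$ and $\zeta$ fix outerly.

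Now return to $X$. The representative of $\phi(\zeta)$ that fixes $B$ corresponds to a lift $\tilde\zeta$ of $\zeta$ to the universal cover of $X$ that commutes with the deck transformations in $B$. The deck transformation $\tilde\zeta^s$ centralizes $B$, so it is trivial. Therefore the fixed set of $\tilde\zeta$ is a non-empty $B$-invariant subtree. By (b) it projects into $X_{S'}$, so a conjugate of $B$ lies in $Q_{S'}$. This conjugate is a free factor of $Q_{S'}$ of full rank, so it equals $Q_{S'}$, which contains $Q_S$.
\end{proof}

\begin{proposition}\label{lift}
The action of $D$ on $F_m$ extends to an action of $G$ that lifts $\phi$. For each $S\subset N$, the group $G_S$ fixes $Q_{N-S}$ pointwise, and if $|S|\le n-3$ it preserves $Q_S$.
\end{proposition}

\begin{proof}
Let $S$ be a $3$-element subset of $N-\{i,j\}$. By Lemma \ref{cages} and \eqref{cage}, $\lambda_{ij}$ fixes $Q_S$ outerly. So does $\e_i\e_j$, and hence so does $\rho_{ij}$. If two such sets $S,S'$ share two elements then $Q_{S\cap S'}$ is non-abelian, so the corresponding representatives agree. Changing $S$ one element at a time, we see that $\phi(\lambda_{ij})$ and $\phi(\rho_{ij})$ have representatives that are the identity on $Q_{N-\{i,j\}}$.

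Evaluate one of Gersten's relators on these representatives. The result is an inner automorphism fixing some $Q_S$ with $|S|\ge n-4$, so it is trivial. We thus obtain an action of $G$ in which each $G_S$ fixes $Q_{N-S}$. It agrees with the given action on $D_S$ when $|S|=3$, because both lift $\phi$ and fix $Q_{N-S}$. Hence it agrees on $D$. Finally, $G_S$ commutes with $\Alt(N-S)$, whose fixed subgroup is $Q_S$ by (a) and (b) when $|S|\le n-3$.
\end{proof}

\section{Maps from a group to its double}

Kan \cite{Kan} proved that a group with an associative, counital comultiplication $\Delta\colon Q\to Q*Q$ is free on the non-trivial elements $x$ for which $\Delta(x)$ is the product of the two copies of $x$. We need a version that is relative to a subgroup and does not assume a counit.

We label the factors of $Q*_KQ$ by $L,R$, and those of $Q*_KQ*_KQ$ by $L,M,R$. Thus $q_L$ is the copy of $q\in Q$ in the left factor. The terms of a reduced form are called syllables.

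\begin{proposition}\label{kan}
Let $K$ be a malnormal subgroup of a group $Q$, and let $\Delta\colon Q\to Q*_KQ$ be a homomorphism that is the identity on $K$. Suppose that $(\Delta*1)\Delta=(1*\Delta)\Delta$, and that $\Delta(q)$ lies in neither factor when $q\notin K$. Call $x\ne1$ \emph{split} if $\Delta(x)=x_Lx_R$, and let $\mathcal B$ be a set of representatives for the $K$-conjugacy classes of split elements. Then $Q$ is the free product of $K$ and a free group with basis $\mathcal B$.
\end{proposition}

\begin{proof}
We first show that every $q\in Q$ lies in $\langle K,\mathcal B\rangle$, by induction on the length of $\Delta(q)$. If $q\notin K$, then $\Delta(q)$ has a reduced form $s_1\cdots s_l$ with $l\ge2$. Interchanging $L$ and $R$ preserves the hypotheses and replaces the split elements by their inverses, so we may assume that $s_l=v_R$.

One obtains a reduced form of $(\Delta*1)\Delta(q)$ by replacing each $L$-syllable with a reduced form of its image under $\Delta$, written in the factors $L,M$. This does not change the number of $R$-syllables, and the last syllable is still $v_R$. One obtains another reduced form of the same element by replacing each $R$-syllable with its image under $\Delta$, written in $M,R$. Each of these images contains at least one $R$-syllable, and therefore exactly one. Comparing last syllables, we find that $\Delta(v)=w_Lv_R$ for some $w\notin K$.

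Associativity applied to $v$ now gives $\Delta(w)=w_Lw_R$, so $w$ is split. Also $\Delta(w^{-1}v)=(w^{-1}v)_R$, so $w^{-1}v\in K$ and $v\in\langle K,\mathcal B\rangle$. Since $\Delta(qv^{-1})=s_1\cdots s_{l-1}w_L^{-1}$ has length less than $l$, the induction is complete.

Next, note that split elements do not lie in $K$. Suppose that $x,y\in\mathcal B$ and $k,k'\in K$ satisfy $xky^{-1}=k'$. Applying $\Delta$ gives $xk'y^{-1}=k'$, so $k=k'$ and $x=kyk^{-1}$. Hence $x=y$, and $k=1$ by malnormality. In the same way, $x^{-1}ky\in K$ only if $x=y$ and $k=1$.

Consider a word $k_0x_1^{e_1}k_1\cdots x_l^{e_l}k_l$, with $l\ge1$, $x_i\in\mathcal B$ and $e_i=\pm1$, which admits no cancellation in the abstract free product. Apply $\Delta$, replacing $x$ by $x_Lx_R$ and $x^{-1}$ by $x_R^{-1}x_L^{-1}$. Consecutive letters lie in the same factor only where $e_i=-e_{i+1}$, and there they combine to give $(x_ik_ix_{i+1}^{-1})_R$ or $(x_i^{-1}k_ix_{i+1})_L$. We have just seen that these do not lie in $K$. So the image has a reduced form of positive length, and the word is non-trivial in $Q$.
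\end{proof}

\section{Maps to $\Out(F_m)$ and $\Aut(F_m)$}

As $G$ is perfect, there is nothing to prove when $m\le1$, so we assume that $m\ge2$.

\begin{proposition}\label{outer}
Let $n\ge18$. If the Nielsen moves act unipotently on $H_1(F_m)$ under $\phi\colon G\to\Out(F_m)$, then $\phi$ is conjugate to some $\delta_r|_G$.
\end{proposition}

\begin{proof}
We use the notation of section 5. We may assume that $r\ge1$, and we let $G$ act on $F_m$ as in Proposition \ref{lift}. Put $Q=Q_1$. For $q\in Q$ define $q_i=g(q)\in Q_i$, where $g\in D$ is any element with $g(a_1)=a_i$. This does not depend on $g$, because $D_{N-1}$ fixes $Q_1$. If $g\in D$ sends $a_i$ to $a_j$, then it sends $q_i$ to $q_j$.

We claim that $\lambda_{ij}$ and $\rho_{ij}$ fix $Q_l$ pointwise for all $l\ne i$. Only $l=j$ is in question, and by conjugating in $D$ it suffices to treat $\lambda_{12}$. The product $\lambda_{32}\lambda_{12}$ preserves $Q_{\{1,2,3\}}$. It commutes with $(1\,3)(4\,5)$, so by (b) it preserves $Q_{N-\{1,3,4,5\}}$. Hence it preserves the intersection $Q_2$, and
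$$\lambda_{12}(Q_2)=\lambda_{32}^{-1}(Q_2)\subset Q_{\{1,2\}}\cap Q_{\{2,3\}}=Q_2 .$$
Conjugating by $(1\,3)(4\,5)$ gives the same inclusion with $1$ and $3$ interchanged, so $\lambda_{12}$ and $\lambda_{32}$ restrict to automorphisms of $Q_2$. By \eqref{st} we have $\lambda_{32}\lambda_{13}=\lambda_{13}\lambda_{12}\lambda_{32}$, and $\lambda_{13}$ is the identity on $Q_2$. So $\lambda_{12}$ is the identity on $Q_2$, as claimed.

Identify $Q*_KQ$ with $Q_{\{1,2\}}$ by $q_L=q_2$ and $q_R=q_1$, and define
$$\Delta(q)=\lambda_{12}(q_1).$$
Conjugating by $A_n$, we see that $\lambda_{ij}(q_i)$ is $\Delta(q)$ written with $L=j$ and $R=i$. Relation \eqref{st} gives $\lambda_{23}\lambda_{12}(q_1)=\lambda_{12}\lambda_{13}(q_1)$. In $Q_3*_KQ_2*_KQ_1$ this says that $(\Delta*1)\Delta(q)=(1*\Delta)\Delta(q)$.

The element $\omega_{12}\omega_{34}$ lies in $D$ and sends $a_2$ to $a_1$, while $\omega_{34}\in G_{\{3,4\}}$ fixes $Q_2$. So $\omega_{12}(q_2)=q_1$, and \eqref{om} gives
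$$\rho_{21}(q_2)=\lambda_{12}\lambda_{21}^{-1}(q_1)=\Delta(q).$$
If $\Delta(q)\in Q_2$ then $q_1\in\lambda_{12}^{-1}(Q_2)=Q_2$. If $\Delta(q)\in Q_1$ then $q_2\in\rho_{21}^{-1}(Q_1)=Q_1$. In either case $q\in K$. Moreover $K$ is a free factor of $Q$, hence malnormal.

Proposition \ref{kan} therefore applies. By (a), $|\mathcal B|=r$, and a basis of $K$ together with the elements $x_i$ ($x\in\mathcal B$, $i\in N$) forms a basis of $F_m$. We have $\lambda_{ij}(x_i)=x_jx_i$ and $\rho_{ij}(x_i)=x_ix_j$ for every $x\in\mathcal B$, and these moves fix all the other basis elements. This is the action $\delta_r$.
\end{proof}

From now on $K$, $Q_S$ and $\Delta$ refer to the action $\delta_r$ itself. Thus $K$ is the factor $F_{m-rn}$, and $Q_S$ is generated by $K$ and the $r$ copies of $F(S)$.

\begin{lemma}\label{unique}
If $\Psi\colon G\to\Aut(F_m)$ and $\delta_r|_G$ induce the same map to $\Out(F_m)$, then they are conjugate by an inner automorphism of $F_m$.
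\end{lemma}

\begin{proof}
If $r=0$ then $\Psi(G)$ is a perfect subgroup of a free group, so it is trivial. Let $r\ge1$. Through $\delta_r$ the group $D$ acts on the rose with $m$ petals, fixing only the vertex and the petals of $K$. The map $\Psi$ lifts this action to the universal cover. There the finite group $D$ fixes a point, and hence a vertex. So after conjugating by an inner automorphism we may assume that $\Psi=\delta_r$ on $D$.

Write $\Psi(g)=\ad_{c(g)}\delta_r(g)$ with $c(g)\in F_m$. Then $c(gh)=c(g)\cdot\delta_r(g)(c(h))$, and $c(ghg^{-1})=\delta_r(g)(c(h))$ for $g\in D$. As $\lambda_{12}$ commutes with $\Alt(N-\{1,2\})$, the element $u=c(\lambda_{12})$ lies in $Q_{\{1,2\}}$. Its image under $(1\,3)(2\,4)$ is $v=c(\lambda_{34})\in Q_{\{3,4\}}$. Since $\lambda_{12}$ and $\lambda_{34}$ commute, $uv=vu$ in $Q_{\{1,2\}}*_KQ_{\{3,4\}}$. This forces one of $u,v$, and hence both, to lie in $K$. So $c$ takes the value $u\in K$ on every Nielsen move, and is a homomorphism $G\to\langle u\rangle$. It is trivial because $G$ is perfect.
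\end{proof}

\begin{thmC}
Let $n\ge18$. A homomorphism from $G$ to $\Aut(F_m)$ or $\Out(F_m)$ is conjugate to some $\delta_r|_G$ if and only if the image of a Nielsen move acts unipotently on $H_1(F_m)$.
\end{thmC}

\begin{proof}
The condition clearly holds for $\delta_r$. Since all Nielsen moves are conjugate, the converse follows from Proposition \ref{outer} and Lemma \ref{unique}.
\end{proof}

\begin{lemma}\label{centralizer}
An element of $\Aut(F_m)$ or $\Out(F_m)$ that centralizes $\delta_r(G)$ centralizes $\delta_r(\Aut(F_n))$.
\end{lemma}

\begin{proof}
We may assume that $r\ge1$. If the outer class of $z\in\Aut(F_m)$ centralizes $\delta_r(G)$, then Lemma \ref{unique}, applied to $z\delta_rz^{-1}$, provides a representative of that class which centralizes $\delta_r(G)$ in $\Aut(F_m)$. So suppose that $z$ itself does.

Then $z$ preserves the fixed subgroups $K$ and $Q=Q_1$ of $A_n$ and $\Alt(N-1)$, and $z(q_i)=z(q)_i$ for $q\in Q$. As $z$ commutes with $\lambda_{12}$, it permutes the split elements. The $r$ copies of $a_1$ are split and pairwise non-conjugate, and by Proposition \ref{kan} there are exactly $r$ classes of split elements. So we may take these copies as $\mathcal B$. For each $x\in\mathcal B$ there are thus $y\in\mathcal B$ and $k\in K$ with $z(x_i)=ky_ik^{-1}$ for all $i$. It follows that $z$ commutes with $\delta_r(\e_1)$.
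\end{proof}

\begin{thmA}
If $n\ge18$ and $m<b(n)$, then every homomorphism $\phi$ from $\Aut(F_n)$ to $\Aut(F_m)$ or $\Out(F_m)$ is standard.
\end{thmA}

\begin{proof}
By Theorem D the Nielsen moves act unipotently on $H_1(F_m)$. By Theorem C we may therefore conjugate $\phi$ to agree with some $\delta_r$ on $G$. Then $z=\delta_r(\e_1)^{-1}\phi(\e_1)$ centralizes $\delta_r(G)$, and so by Lemma \ref{centralizer} it centralizes the whole image of $\delta_r$. In particular $z^2=\phi(\e_1)^2=1$. Setting $\theta(-1)=z$, we have $\phi(g)=\delta_r(g)\theta(\det g)$ for all $g$.
\end{proof}

\begin{corB}
If $n\ge18$, $m<b(n)$ and $m\ne n$, then every homomorphism $\Out(F_n)\to\Out(F_m)$ has image of order at most $2$.
\end{corB}

\begin{proof}
The induced map $G\to\Out(F_m)$ is conjugate to some $\delta_r|_G$, and it kills $\ad_{a_1}$. Suppose that $r\ge1$. Since $m\ne n$, we have $F_m=F_n*B$, where $F_n$ is the first copy and $B\ne1$ is invariant under $\delta_r$. The automorphism $\delta_r(\ad_{a_1})$ is inner and restricts to $\ad_{a_1}$ on $F_n$, so it is conjugation by $a_1\in F_n$. But this does not preserve $B$. Hence $r=0$, and the homomorphism factors through $\det$.
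\end{proof}

\end{document}
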